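\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Rep{{\mathcal R}}
\def\PSL{{\mathrm{PSL}_2(\R)}}
\def\SL{{\mathrm{SL}_2(\R)}}
\def\GL{{\mathrm{GL}_2(\R)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title[Fuchsian representations and homology equivalences]
{Fuchsian Representations, Homology Equivalences, and the Gromov Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification:} 57M07, 20J05, 20F12.}

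\begin{abstract}
We show that a homology equivalence from a closed surface of genus
$g\ge2$ to a finite complex preserves the Gromov norm $4g-4$ of the
fundamental class. The reason is that almost every Fuchsian
representation of the surface group extends to the fundamental group of
the complex. We obtain the extension over a field extension of odd
degree, by counting the places at which a quaternion algebra stays a
division algebra. It follows that Kneser's inequality holds in every
homology surface, and that Levine's algebraic closure of a non-abelian
free group has infinite commutator width. Our results complement the
theorem of Stallings on nilpotent quotients and the theorem of
Gerstenhaber and Rothaus on compact groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gromov norm $\|\alpha\|$ of a real homology class $\alpha$ is the
infimum of the $\ell^1$-norms of the singular cycles which represent
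it~\cite{Gr}. For the closed oriented surface $\Sigma_g$ of genus
$g\ge2$ one has
\begin{equation}\label{eq:norm}
\|[\Sigma_g]\|=4g-4 .
\end{equation}
This contains Kneser's inequality~\cite{Kn}: if a closed connected
oriented surface $S$ maps to $\Sigma_g$ with degree $d\ne0$, then
\begin{equation}\label{eq:kneser}
\mathrm{genus}(S)\ \ge\ |d|(g-1)+1 .
\end{equation}
The problem treated in this paper is whether \eqref{eq:norm}
and~\eqref{eq:kneser} remain true when $\Sigma_g$ is followed by a
homology equivalence
$$f\colon \Sigma_g\longrightarrow X$$
to a finite complex. In dimension three the corresponding statement is
false, since a hyperbolic homology sphere maps to $S^3$ by a homology
equivalence.

Stallings~\cite{St} proved that a homomorphism which is bijective on
$H_1$ and surjective on $H_2$ induces isomorphisms of all lower central
quotients. This is the fact behind the concordance invariance of
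Milnor's link invariants. Cochran and Harvey~\cite{CH} found a
counterpart for the derived series. However, the quotients in these
theorems are amenable, and the Gromov norm vanishes on their homology
in positive degrees. The cup product on $X$ gives only
$\mathrm{genus}(S)\ge g$, whatever the value of $d$.

There are also extension theorems for representations. Gerstenhaber and
Rothaus~\cite{GR} solved non-singular systems of equations in compact
connected Lie groups by computing the degree of a map, and
Levine~\cite{Le2} applied an extension theorem for unitary
representations of free groups to link concordance. The Milnor--Wood
inequality, which computes~\eqref{eq:norm}, needs the non-compact group
$\PSL$. For this group word maps need not be proper, so the degree
argument is not available.

\medskip

We prove that nevertheless almost every Fuchsian representation of
$\pi_1(\Sigma_g)$ extends to a representation $\pi_1(X)\to\PSL$.
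Consequently
\begin{equation}\label{eq:main}
\|f_*[\Sigma_g]\|=4g-4 ,
\end{equation}
and~\eqref{eq:kneser} holds for every surface in $X$ which represents
$d\,f_*[\Sigma_g]$. It is enough to assume that $H^2(X,\Sigma_g;\Z)=0$.

For example, let $u_1,v_1,u_2,v_2$ be arbitrary words in the free group
of rank four whose classes form a basis of its abelianization, and let
$X$ be the $2$-complex with the single relator $[u_1,v_1][u_2,v_2]$.
Then a surface which represents ten times the $2$-cell has genus at
least $11$. The cup product gives the bound $2$.

The same method applies to free groups. Let $F$ be free on
$x_1,\ldots,x_m$, where $m\ge2$. In the pronilpotent completion of $F$,
every power of $[x_1,x_2]$ is a product of $m$ commutators. We show that
in the algebraic closure $\overline F$, which Levine~\cite{Le1}
introduced for the study of link concordance, the element $[x_1,x_2]^n$
needs at least $(n+1)/2$ commutators.

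\medskip

The closest earlier results known to us concern homomorphisms which
preserve stable commutator length. Calegari and Walker~\cite{CW} proved
this property for random homomorphisms of free groups,
Marchand~\cite{Ma} for inclusions of homologically injective
subsurfaces, and Fournier-Facio~\cite{FF} for the inclusion of a free
group in its $\Q$-completion. In these results the target is a group of
a specific kind, while here it is any finitely generated group subject
to a condition on homology. On the other hand, we only treat classes
which are detected by $\PSL$, and we do not prove the Isometry
Conjecture of~\cite{CW}. We do not know of a place where
\eqref{eq:main} has been stated, either as a theorem or as a conjecture.

\medskip

The proof moves a Fuchsian representation along a rational curve with
parameter $u$. The representations are Fuchsian near $u=1$, are trivial
at $u=0$, and lie in a compact group up to scalars for $u<0$. At $u=0$
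the argument of Stallings gives a unique formal extension. This extension
is algebraic, and its uniqueness forces its field of definition to have
odd degree over $\R(u)$. A real polynomial of odd degree has a real root,
so the extension can be specialized near $u=1$.

The passage between $\mathrm{SU}(2)$ and $\SL$ at a reducible
representation is familiar from knot theory, see~\cite{HPS}. Its
description through the ramification of a quaternion algebra over a
curve of characters is used by Chinburg, Reid and Stover~\cite{CRS}. The
new step is the parity count of Section~\ref{sec:parity}.

\medskip

Section~\ref{sec:statement} contains the statements. In
Section~\ref{sec:euler} we recall the Milnor--Wood inequality and reduce
\eqref{eq:main} to the extension theorem. The Parity Lemma is proved in
Section~\ref{sec:parity}, and the curves to which it applies are
constructed in Section~\ref{sec:families}. The two are combined in
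Section~\ref{sec:ext}. Section~\ref{sec:appl} gives applications to
manifolds, and Section~\ref{sec:free} deals with free groups and their
algebraic closures.

\section{Stallings maps and statement of results}\label{sec:statement}

\begin{definition}
A homomorphism $f\colon A\to B$ of finitely generated groups is a
\emph{Stallings map} if
\begin{itemize}
\item[(i)] $H_1(A;\Q)\to H_1(B;\Q)$ is injective;
\item[(ii)] the cokernel of $H_1(A;\Z)\to H_1(B;\Z)$ is torsion-free;
\item[(iii)] $H_2(A;\Q)\to H_2(B;\Q)$ is surjective.
\end{itemize}
It is \emph{strict} if the cokernel in (ii) is zero.
\end{definition}

\begin{lemma}\label{lem:spaces}
Let $X$ and $Y$ be connected finite complexes or connected compact
manifolds, and let $f\colon Y\to X$ be a map with $H^2(X,Y;\Z)=0$. Then
$\pi_1(Y)\to\pi_1(X)$ is a Stallings map.
\end{lemma}

\begin{proof}
By the universal coefficient theorem, $H_1(X,Y;\Z)$ is torsion-free and
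$H_2(X,Y;\Q)=0$. The exact sequence of the pair gives (i) and (ii). It
also shows that $H_2(Y;\Q)$ maps onto $H_2(X;\Q)$. The latter group maps
onto $H_2(\pi_1(X);\Q)$, and the composition factors through
$H_2(\pi_1(Y);\Q)$. This gives (iii).
\end{proof}

In particular the lemma applies to every integral homology equivalence.
Our first theorem compares $f$ with an arbitrary map to a surface.

\begin{theorem}\label{thm:norm}
Let $f\colon Y\to X$ be as in Lemma~\ref{lem:spaces}, and let
$h\colon Y\to\Sigma_g$ be any map, where $g\ge2$. Then
$$\|f_*\alpha\|\ \ge\ \|h_*\alpha\|
\qquad\text{for all }\alpha\in H_2(Y;\R).$$
If $Y=\Sigma_g$, then $\|f_*[\Sigma_g]\|=4g-4$.
\end{theorem}

\begin{remark}
The hypothesis on second homology cannot be omitted. The map from
$\Sigma_g$ to its Jacobian torus is an isomorphism on $H_1$, and the
Gromov norm vanishes on $H_2$ of a torus.
\end{remark}

From now on $\pi$ denotes either a free group of finite rank or the group
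$\pi_1(\Sigma_g)$ with $g\ge2$. In the first case we put
$\Rep(\pi)=\Hom(\pi,\PSL)$. In the second case
$\Rep(\pi)\subset\Hom(\pi,\PSL)$ is the set of \emph{Fuchsian}, that is,
discrete and faithful, representations. It is a union of two connected
components and is a manifold~\cite{Go}.

\begin{theorem}\label{thm:ext}
Let $f\colon A\to B$ be a Stallings map and let $h\colon A\to\pi$ be any
homomorphism. Then for all $\sigma$ in an open dense subset of
$\Rep(\pi)$ there is a homomorphism $\tilde\sigma\colon B\to\PSL$ with
$$\tilde\sigma\circ f=\sigma\circ h .$$
\end{theorem}

The basic case is $A=\pi$ with $h$ the identity. For free groups we
deduce the following bound, where $\scl$ denotes stable commutator
length.

\begin{theorem}\label{thm:scl}
Let $F$ be free on $x_1,\ldots,x_m$, let $1\le g\le m/2$, and put
$$w=[x_1,x_2]\cdots[x_{2g-1},x_{2g}].$$
Let $f\colon F\to B$ be either a Stallings map or the map from $F$ to its
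algebraic closure $\overline F$. If $n\ge1$ and $f(w)^n$ is a product of
$k\ge1$ commutators in $B$, then
\begin{equation}\label{eq:cl}
2k-1\ \ge\ n(2g-1).
\end{equation}
Hence $\scl_B(f(w))=g-\frac12$. In particular, $\overline F$ has infinite
commutator width.
\end{theorem}

\section{The Euler class and the Gromov norm}\label{sec:euler}

We begin with the deduction of Theorem~\ref{thm:norm} from
Theorem~\ref{thm:ext}, which explains why real representations are
needed.

A homomorphism $\sigma\colon\pi_1(X)\to\PSL$ defines a flat circle bundle
over $X$ with fibre $\R P^1$. Denote its Euler class by
$e(\sigma)\in H^2(X;\Z)$. We use the inequality of Milnor~\cite{Mi} and
Wood~\cite{Wo} in the form
\begin{equation}\label{eq:mw}
|\langle e(\sigma),\beta\rangle|\ \le\ \tfrac12\,\|\beta\|
\qquad\text{for all }\beta\in H_2(X;\R),
\end{equation}
see~\cite{Fr}. If $X=\Sigma_g$ and $\sigma$ is Fuchsian, then the bundle
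is the unit tangent bundle up to orientation, so that
\begin{equation}\label{eq:fuchs}
\langle e(\sigma),[\Sigma_g]\rangle=\pm(2g-2).
\end{equation}
As this number is even, $\sigma$ lifts to $\SL$.

\begin{proof}[Proof of Theorem~\ref{thm:norm}, assuming
Theorem~\ref{thm:ext}]
Choose a Fuchsian representation $\sigma$ and a homomorphism
$\tilde\sigma\colon\pi_1(X)\to\PSL$ with
$\tilde\sigma\circ f_*=\sigma\circ h_*$. Then
$f^*e(\tilde\sigma)=h^*e(\sigma)$. Write $h_*\alpha=d\,[\Sigma_g]$ with
$d\in\R$. By \eqref{eq:mw}, \eqref{eq:fuchs} and~\eqref{eq:norm},
$$\|f_*\alpha\|\ \ge\ 2\,|\langle e(\tilde\sigma),f_*\alpha\rangle|
=2\,|\langle e(\sigma),h_*\alpha\rangle|=|d|(4g-4)=\|h_*\alpha\| .$$
For the last statement take $h$ to be the identity. The opposite
inequality holds because maps do not increase the norm.
\end{proof}

\section{A Parity Lemma}\label{sec:parity}

Let $K=\R(u)$, and let $H$ be the quaternion algebra over $K$ with basis
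$1,i,j,ij$ and relations
$$i^2=-1,\qquad j^2=u,\qquad ij=-ji .$$
For a field $L\supset K$ we write $H_L=H\otimes_KL$. The conjugate of $x$
is $\bar x$, its trace is $T(x)=x+\bar x$, and its norm is
$N(x)=x\bar x$. The \emph{coordinates} of $x=x_0+x_1i+x_2j+x_3ij$ are
$x_0,\ldots,x_3$, and
$$N(x)=(x_0^2+x_1^2)-u\,(x_2^2+x_3^2).$$

Let $e$ be an odd positive integer. Put $K_e=\R((u^{1/e}))$, with
valuation $\ord$ normalized by $\ord u=1$. For $x\in H_{K_e}$, the two
terms of $N(x)$, when non-zero, have orders in $\frac2e\Z$ and in
$1+\frac2e\Z$. These sets are disjoint since $e$ is odd. Therefore
\begin{equation}\label{eq:nu}
\nu(x):=\tfrac12\ord N(x)
=\min\{\ord x_0,\ \ord x_1,\ \ord x_2+\tfrac12,\ \ord x_3+\tfrac12\}.
\end{equation}
It follows that $H_{K_e}$ is a division algebra and that $\nu$ is a
complete valuation on it, with values in $\frac1{2e}\Z$. In particular,
$H$ is a division algebra. For $s\in\frac1{2e}\Z$ the quotient
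$$\gr_s=\{\nu\ge s\}/\{\nu>s\}$$
is a real vector space, and $\gr_0$ is the \emph{commutative} field $\C$.

For $s>0$ consider the groups
$$U=1+\{\nu>0\},\qquad U^s=1+\{\nu\ge s\},\qquad U^{>s}=1+\{\nu>s\}.$$
Conjugation by $U$ preserves $\nu$ and acts trivially on every $\gr_s$.
Thus we have central extensions
\begin{equation}\label{eq:central}
0\longrightarrow\gr_s\longrightarrow U/U^{>s}\longrightarrow
U/U^s\longrightarrow1 ,
\end{equation}
and $U$ is the inverse limit of the groups $U/U^s$.

\begin{definition}
A \emph{family} of representations of a group $A$ is a homomorphism
$\rho\colon A\to H^\times$ such that $\nu(\rho(a)-1)>0$ for all $a\in A$.
Given $f\colon A\to B$ and a field $L\supset K$, an \emph{extension of
$\rho$ over $L$} is a homomorphism $\tilde\rho\colon B\to H_L^\times$
with $\tilde\rho\circ f=\rho$.
\end{definition}

\begin{proposition}[{\bf Parity Lemma}]\label{prop:parity}
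Let $f\colon A\to B$ be a strict Stallings map. Then every family $\rho$
of representations of $A$ has an extension over a finite field extension
of $K$ of odd degree.
\end{proposition}

We prepare the proof with two lemmas, in which $f$ and $\rho$ are as in
the proposition. We shall use repeatedly the following restatement of
strictness.
\begin{equation}\label{eq:star}
\begin{gathered}
\text{A homomorphism from $B$ to an abelian group}\\
\text{which is trivial on $f(A)$ is trivial.}
\end{gathered}
\end{equation}
The first lemma is a form of the argument in~\cite{St}.

\begin{lemma}\label{lem:local}
For every odd $e$ the family $\rho$ has exactly one extension over $K_e$.
This extension takes values in $U$.
\end{lemma}

\begin{proof}
Let $\tilde\rho$ be an extension over $K_e$. By~\eqref{eq:star} the
homomorphism $\nu\circ\tilde\rho\colon B\to\Q$ is zero. Hence we can
reduce $\tilde\rho$ to a homomorphism $B\to\gr_0^\times=\C^\times$, which
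is again trivial by~\eqref{eq:star}. Thus $\tilde\rho(B)\subset U$.

If two extensions agree modulo $U^s$, then by~\eqref{eq:central} they
differ modulo $U^{>s}$ by a homomorphism $B\to\gr_s$. This homomorphism
vanishes on $f(A)$, so it is zero. Induction on $s$ proves uniqueness.

For existence, note that conditions (i) and (iii) say that, for every
$\Q$-vector space $M$ with trivial action, $H^1(B;M)\to H^1(A;M)$ is
surjective and $H^2(B;M)\to H^2(A;M)$ is injective. Suppose that we have
a homomorphism $B\to U/U^s$ which extends $\rho$ modulo $U^s$. This is
trivially the case for $s=\frac1{2e}$. The obstruction to lifting it
in~\eqref{eq:central} lies in $H^2(B;\gr_s)$. It restricts to zero on
$A$, because $\rho$ provides a lift there. Hence there is a lift
$\tau\colon B\to U/U^{>s}$. The map $a\mapsto\rho(a)\tau(f(a))^{-1}$ is a
homomorphism $A\to\gr_s$, so it equals $\lambda\circ f$ for some
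homomorphism $\lambda\colon B\to\gr_s$. Then $\lambda\tau$ is a lift
which extends $\rho$ modulo $U^{>s}$. The inverse limit of these lifts is
the required extension.
\end{proof}

Let $\tilde\rho$ be the extension over $K_1=\R((u))$, and let
$L\subset K_1$ be the field generated over $K$ by the coordinates of all
$\tilde\rho(b)$, $b\in B$. Since $B$ is finitely generated, so is the
field extension $L/K$.

\begin{lemma}\label{lem:alg}
The degree $[L:K]$ is finite.
\end{lemma}

\begin{proof}
In characteristic zero it suffices to show that every $K$-linear
derivation $D$ of $L$ is zero. Applied to coordinates, $D$ defines a
derivation of $H_L$. Put $z(b)=D(\tilde\rho(b))\,\tilde\rho(b)^{-1}$.
Then $z$ vanishes on $f(A)$, and
$$z(bb')=z(b)+\tilde\rho(b)\,z(b')\,\tilde\rho(b)^{-1}.$$
Suppose that $z\ne0$, and let $s$ be the least value of $\nu(z(b))$ as
$b$ runs through a finite generating set of $B$. Then $s$ is finite, and
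$\nu(z(b))\ge s$ for all $b\in B$. Since $U$ acts trivially on $\gr_s$,
the class of $z(b)$ in $\gr_s$ defines a non-zero homomorphism
$B\to\gr_s$. This contradicts~\eqref{eq:star}. Hence $z=0$, so $D$
vanishes on the generators of $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parity}]
We show that $[L:K]$ is odd. Write
$$L\otimes_KK_1=L_1\times\cdots\times L_r ,$$
where the $L_q$ are finite field extensions of $K_1$. Then
$[L:K]=\sum_q[L_q:K_1]$. The inclusion $L\subset K_1$ defines one of the
factors, and this factor has degree one. It remains to see that no other
factor has odd degree.

Suppose that $[L_q:K_1]=e$ is odd. The residue field of $L_q$ has odd
degree over $\R$, so it equals $\R$, and $L_q/K_1$ is totally ramified.
Thus $u$ is a unit times the $e$-th power of a uniformizer. As $e$ is
odd, Hensel's lemma shows that every unit is an $e$-th power. Hence $L_q$
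is isomorphic to $K_e$ over $K_1$.

Let $\iota\colon L\to L_q=K_e$ be the resulting $K$-embedding. Applying
$\iota$ to the coordinates of $\tilde\rho$, we get an extension of $\rho$
over $K_e$. By Lemma~\ref{lem:local} it coincides with $\tilde\rho$,
regarded as an extension over $K_e$ through $K_1\subset K_e$. The
coordinates generate $L$, so $\iota$ is the inclusion
$L\subset K_1\subset K_e$. Since $L_q$ is generated by $\iota(L)$ and
$K_1$, it is the factor defined by the inclusion.
\end{proof}

\section{Families of representations of free groups and surface groups}
\label{sec:families}

An element of $H$ is \emph{regular} at $t\in\R$ if its coordinates have
no pole at $u=t$. For $t>0$, its \emph{value} at $t$ is the real matrix
obtained by the substitution
$$u\mapsto t,\qquad
i\mapsto\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
j\mapsto\sqrt t\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
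This substitution respects products, and it takes $T$ and $N$ to the
trace and the determinant. We identify every real $2\times2$ matrix with
the unique quaternion with constant coordinates which has this matrix as
its value at $1$.

A family $\rho$ is regular at $t$ if all $\rho(a)$ are. For a finitely
generated group this excludes only finitely many $t$. The values at $t$
then form a representation $\rho_t$ in $\GL$, which depends continuously
on $t$.

\begin{proposition}\label{prop:family}
For every $\sigma\in\Rep(\pi)$ there is a family $\rho$ of
representations of $\pi$, regular at $1$, such that $\rho_1$ is a lift of
$\sigma$ to $\SL$.
\end{proposition}

For $P\in\SL$ put
\begin{equation}\label{eq:line}
\ell(P)=1+u\,(P-1)\in H .
\end{equation}
Then $\nu(\ell(P)-1)\ge1$, both $\ell(P)$ and its inverse are regular at
$1$, and the value of $\ell(P)$ there is $P$. Applied to lifts of the
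generators, this proves the proposition when $\pi$ is free. For a surface
group we must also satisfy the relation. We use the following form of
weak approximation.

\begin{lemma}\label{lem:patch}
Let $z',z''\in H$, with $z''$ regular at $1$. Then there are $K$-linear
combinations $z$ of $z'$ and $z''$ which are regular at $1$, have the
same value there as $z''$, and have $\nu(z-z')$ arbitrarily large.
\end{lemma}

\begin{proof}
Take $z=(1-u^n)^kz'+u^nz''$, where $k\ge1$ exceeds the order of the pole
of $z'$ at $1$ and $n$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family} for
$\pi=\pi_1(\Sigma_g)$]
Our convention is $[a,b]=aba^{-1}b^{-1}$. Lift $\sigma$ to $\SL$, and let
$P_1,Q_1,\ldots,P_g,Q_g$ be the images of the standard generators. We
send the first $2g-2$ generators to $\ell(P_r)$ and $\ell(Q_r)$, $r<g$,
and put
$$c=\Bigl(\prod_{r<g}[\ell(P_r),\ell(Q_r)]\Bigr)^{-1}.$$
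Then $N(c)=1$ and $\nu(c-1)\ge2$. The value of $c$ at $1$ is
$C=[P_g,Q_g]$, which is not the identity because $\sigma$ is faithful.

Write $Z=P_g^{-1}$ and $Q=Q_g$, so that
\begin{equation}\label{eq:at1}
QZ=ZCQ .
\end{equation}
It suffices to find $x,b\in H\cap U$, regular at $1$ with values $Z$ and
$Q$, such that
\begin{equation}\label{eq:conj}
bx=xcb .
\end{equation}
Indeed, \eqref{eq:conj} says that $[x^{-1},b]=c$, so we can send the last
two generators to $x^{-1}$ and $b$.

\smallskip
\emph{Choice of $x$.} We need $x$ and $xc$ to have the same trace. In
other words, $x$ must lie in the kernel of the $K$-linear form
$$\lambda(x)=T(x(c-1)).$$

Write $c=c_0+\gamma$ with $c_0\in K$ and $T(\gamma)=0$.
By~\eqref{eq:nu} we have $\nu(\gamma)\ge2$ and $\nu(1+c_0)=0$. The
equation $N(c)=1$ reads $(1-c_0)(1+c_0)=N(\gamma)$. As $c\ne1$, it
follows that $\gamma\ne0$ and $\nu(1-c_0)=2\nu(\gamma)$. Hence
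$$\xi=(1-c_0)\gamma^{-1}$$
has trace zero and $\nu(\xi)\ge2$. Choose a non-zero $\eta\in H$ with
$T(\eta)=T(\eta\gamma)=0$. After multiplying by a power of $u$, we may
assume that $\nu(\eta)\in\{\frac12,1\}$. The element $x'=1+\xi+\eta$
satisfies
$$\lambda(x')=2(c_0-1)+T(\xi\gamma)=0 ,$$
and it has $\nu(x'-1)>0$ and $\nu(x'-\bar x')\le1$.

The coefficients of $\lambda$ are regular at $1$. They do not all vanish
there, since $C\ne1$ and the trace form is non-degenerate. Choose a
constant quaternion $y$ such that $\lambda(y)$ does not vanish at $1$.
By~\eqref{eq:at1} the matrices $Z$ and $ZC$ are conjugate, so
$\lambda(Z)$ vanishes at $1$. Thus
$$x''=Z-\frac{\lambda(Z)}{\lambda(y)}\,y$$
lies in $\ker\lambda$, is regular at $1$, and has the value $Z$ there.

Apply Lemma~\ref{lem:patch} to $x'$ and $x''$. We obtain
$x\in U\cap\ker\lambda$ with value $Z$ at $1$, such that
$\delta=x-\bar x$ satisfies $\nu(\delta)\le1$.

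\smallskip
\emph{Choice of $b$.} The elements $x$ and $xc$ have the same trace and
the same norm. For $z\in H$ put
$$b(z)=xc\,z-z\,\bar x .$$
Using $(xc)^2=T(x)\,xc-N(x)$ and $\bar x=T(x)-x$, we find
$$xc\,b(z)=xc\,z\,x-N(x)\,z=b(z)\,x .$$
So every $b(z)$ solves~\eqref{eq:conj}.

Let $z'=\delta^{-1}$. Since $\delta$ commutes with $x$, we have
$$b(z')=1+x(c-1)\delta^{-1}.$$
This lies in $U$, because $\nu(c-1)\ge2>\nu(\delta)$.

The matrix $Z$ is hyperbolic, so the value $\Delta=Z-Z^{-1}$ of $\delta$
at $1$ is invertible. Let $z''$ be the constant quaternion corresponding
to the matrix $Q\Delta^{-1}$. By~\eqref{eq:at1}, the value of $b(z'')$ at
$1$ is
$$ZCQ\Delta^{-1}-Q\Delta^{-1}Z^{-1}=Q\,(Z-Z^{-1})\,\Delta^{-1}=Q .$$
Apply Lemma~\ref{lem:patch} to $z'$ and $z''$, and take $z$ with
$\nu(z-z')>0$. Then $\nu(b(z)-b(z'))>0$, so $b=b(z)$ lies in $U$. It is
regular at $1$ with value $Q$. This completes the construction.
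\end{proof}

\section{The extension theorem}\label{sec:ext}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
We first reduce to the strict case. The cokernel of
$H_1(A;\Z)\to H_1(B;\Z)$ is free abelian, say of rank $k$. Choose
elements of $B$ which represent a basis of it. Together with $f$ they
define a strict Stallings map $A*F_k\to B$, where $F_k$ is free of rank
$k$. Extend $h$ trivially to $F_k$. The theorem for this map implies the
theorem for $f$, so we may assume that $f$ is strict.

Let $\mathcal E\subset\Rep(\pi)$ be the set of $\sigma$ for which
$\tilde\sigma$ exists. We show that $\mathcal E$ is dense. Fix
$\sigma\in\Rep(\pi)$, and let $\rho$ be the family given by
Proposition~\ref{prop:family}. Then $\rho\circ h$ is a family of
representations of $A$. By the Parity Lemma it has an extension
$\tilde\rho$ over a field $L=K(\theta)$, where the monic minimal
polynomial $\Phi$ of $\theta$ has odd degree.

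Choose a finite generating set of $B$ which is closed under inversion,
and write the coordinates of its image under $\tilde\rho$ as polynomials
in $\theta$ with coefficients in $K$. For all but finitely many $t>0$,
these coefficients and those of $\Phi$ belong to the ring
$\mathcal O_t\subset K$ of functions regular at $t$, and $\rho$ is
regular at $t$. For such $t$, the polynomial obtained from $\Phi$ by
setting $u=t$ has a real root. This root defines a ring homomorphism
$\mathcal O_t[\theta]\to\R$ which extends evaluation at $t$. Applying it
to $\tilde\rho$, we obtain a homomorphism
$$\tilde\rho_t\colon B\to\GL\qquad\text{with}\qquad
\tilde\rho_t\circ f=\rho_t\circ h .$$

If $t$ is close to $1$, then $\rho_t$ has positive determinant.
By~\eqref{eq:star}, so does $\tilde\rho_t$. Dividing by scalars, we get
representations $\sigma_t$ of $\pi$ and $\tilde\sigma_t$ of $B$ in
$\PSL$. As $t\to1$, the representations $\sigma_t$ converge to $\sigma$.
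Since $\Rep(\pi)$ is open in $\Hom(\pi,\PSL)$, they eventually belong to
$\mathcal E$. Thus $\mathcal E$ is dense.

Finally, $\Hom(B,\PSL)$ is a semi-algebraic set, because $B$ is finitely
generated. By the Tarski--Seidenberg theorem, $\mathcal E$ is
semi-algebraic. Its complement in the manifold $\Rep(\pi)$ is then a
semi-algebraic set with empty interior. Such a set is nowhere
dense~\cite{BCR}.
\end{proof}

\begin{remark}
Condition (ii) is used to show that an extension over $K_e$ takes values
in $U$. Without it there may be further extensions, which reduce to
non-trivial characters of $B$, and the parity count breaks down. We do
not know whether Theorem~\ref{thm:norm} holds for all rational homology
equivalences.
\end{remark}

\section{Consequences for manifolds}\label{sec:appl}

Our first corollary applies, for instance, to a compact topological
$4$-manifold which contains $\Sigma_g$ as a homology spine. The surfaces
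in it need not be embedded or immersed.

\begin{corollary}\label{cor:kneser}
Let $X$ be a connected finite complex or a connected compact manifold,
and let $f\colon\Sigma_g\to X$ satisfy $H^2(X,\Sigma_g;\Z)=0$, where
$g\ge2$. If a closed connected oriented surface $S$ maps to $X$ and
represents $d\,f_*[\Sigma_g]$, where $d$ is a non-zero integer, then
$$\mathrm{genus}(S)\ \ge\ |d|(g-1)+1 .$$
The bound is attained for every $d$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:norm} we have $\|[S]\|\ge|d|(4g-4)>0$. Hence $S$ has
genus at least two, and we apply~\eqref{eq:norm} to $S$. Connected covers
of $\Sigma_g$ give equality.
\end{proof}

A map from a $3$-manifold to a surface bounds the Thurston norm from
below. This bound holds in the whole homology cobordism class.

\begin{corollary}
Let $M$ be a closed connected oriented $3$-manifold, let
$h\colon M\to\Sigma_g$ be a map with $g\ge2$, and let
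$\alpha\in H_2(M;\Z)$ satisfy $h_*\alpha=d\,[\Sigma_g]$. Let $W$ be a
topological integral homology cobordism from $M$ to $M'$. Then the class
$\alpha'\in H_2(M';\Z)$ which corresponds to $\alpha$ has Thurston norm
at least $|d|(2g-2)$.
\end{corollary}

\begin{proof}
The classes $\alpha$ and $\alpha'$ have the same image in $W$. By
Theorem~\ref{thm:norm} for the inclusion $M\subset W$, this image has
norm at least $|d|(4g-4)$. Hence so does $\alpha'$. The Gromov norm is at
most twice the Thurston norm.
\end{proof}

A \emph{homology cylinder} over $\Sigma_g$ is a compact oriented
$3$-manifold $M$ whose boundary consists of two copies $\Sigma^+$ and
$\Sigma^-$ of $\Sigma_g$, both included by integral homology
equivalences. It defines a correspondence between the two Teichm\"uller
spaces in the following sense.

\begin{corollary}
Let $M$ be a homology cylinder over $\Sigma_g$, where $g\ge2$. For an
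open dense set of hyperbolic structures on $\Sigma^+$, the holonomy
extends to a representation $\pi_1(M)\to\PSL$ whose restriction to
$\Sigma^-$ is again the holonomy of a hyperbolic structure.
\end{corollary}

\begin{proof}
The extension is given by Theorem~\ref{thm:ext}. The two boundary
surfaces are homologous, so the restriction to $\Sigma^-$ has Euler
number $\pm(2g-2)$. By Goldman's theorem~\cite{Go}, a representation
with this Euler number is Fuchsian.
\end{proof}

\section{The case of free groups}\label{sec:free}

We need two standard facts, for which we refer to~\cite{Ca}. First, the
translation number $\tau$ on the universal cover of $\PSL$ is a
continuous homogeneous quasimorphism of defect $1$, normalized to be
$\pm1$ on the generators of the centre. It takes integer values on lifts
of hyperbolic elements, and its absolute value on a product of $k\ge1$
commutators is at most $2k-1$. Second, let $\sigma$ be the holonomy of a
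compact hyperbolic surface of genus $g$ with one geodesic boundary
component, and let $w$ be the boundary word. Then every lift of $\sigma$
to the universal cover sends $w$ to an element with translation number
$\pm(2g-1)$.

About the algebraic closure we use only the following property, proved by
Levine~\cite{Le1}. The group $\overline F$ is the direct limit of a
sequence
$$F=B_0\longrightarrow B_1\longrightarrow B_2\longrightarrow\cdots$$
of finitely presented groups such that each $F\to B_r$ is bijective on
$H_1(\,\cdot\,;\Z)$ and surjective on $H_2(\,\cdot\,;\Z)$.

\begin{proof}[Proof of Theorem~\ref{thm:scl}]
Assume first that $f$ is a Stallings map. Let $h$ be the retraction of
$F$ onto the free group $\pi$ on $x_1,\ldots,x_{2g}$ which kills the
other generators. By the two facts above, the set of
$\sigma\in\Rep(\pi)$ whose lifts send $w$ to an element of translation
number $\pm(2g-1)$ has non-empty interior. By Theorem~\ref{thm:ext}, for
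some $\sigma$ in this set there is $\tilde\sigma\colon B\to\PSL$ with
$\tilde\sigma\circ f=\sigma\circ h$.

Conditions (i) and (ii) show that $H_1(B;\Z)$ is free abelian, and (iii)
shows that $H_2(B;\Z)$ is a torsion group. Hence $H^2(B;\Z)=0$, and
$\tilde\sigma$ lifts to the universal cover of $\PSL$. Let $\varphi$ be
the composition of this lift with $\tau$. If $f(w)^n$ is a product of $k$
commutators, then
$$n(2g-1)=|\varphi(f(w)^n)|\ \le\ 2k-1 .$$

Now let $B=\overline F$. An expression of $f(w)^n$ as a product of $k$
commutators already holds in some $B_r$, and $F\to B_r$ is a Stallings
map. So \eqref{eq:cl} holds in this case too.

In both cases \eqref{eq:cl} gives $\scl_B(f(w))\ge g-\frac12$. The
opposite inequality holds for any product of $g$ commutators~\cite{Ca}.
Taking $g=1$ and letting $n$ grow, we see that the commutator width of
$\overline F$ is infinite.
\end{proof}

For example, let $x_1$ and $x_2$ be meridians of two components of a
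topologically slice link. The free group on the meridians maps to the
group of the complement of the slice disks by a Stallings map. Thus, for
every choice of slice disks, $[x_1,x_2]^n$ needs at least $(n+1)/2$
commutators in that group.

Finally we compare $\overline F$ with the pronilpotent completion
$\widehat F=\varprojlim F/\gamma_rF$, where $\gamma_rF$ is the lower
central series.

\begin{corollary}
Let $F$ be free on $x_1,\ldots,x_m$, where $m\ge2$, and let $n\ge2m$.
The equation
$$[x_1,y_1]\cdots[x_m,y_m]=[x_1,x_2]^n$$
in the unknowns $y_1,\ldots,y_m$ has a solution in $\widehat F$, but has
no solution in $\overline F$.
\end{corollary}

\begin{proof}
A solution in $\overline F$ would give $2m-1\ge n$ by~\eqref{eq:cl}. To
solve the equation in $\widehat F$, start from $y_q=1$, which is a
solution modulo $\gamma_2F$. Suppose that we have a solution modulo
$\gamma_{r+1}F$. Replacing each $y_q$ by $y_qz_q$, with
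$z_q\in\gamma_rF$, multiplies the left-hand side by $\prod_q[x_q,z_q]$
modulo $\gamma_{r+2}F$. Every element of $\gamma_{r+1}F/\gamma_{r+2}F$
has this form, so we can obtain a solution modulo $\gamma_{r+2}F$. These
solutions converge in $\widehat F$.
\end{proof}

\begin{thebibliography}{HPS}

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real
algebraic geometry}, Springer, 1998.

\bibitem[Ca]{Ca} D.~Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical
Society of Japan, 2009.

\bibitem[CW]{CW} D.~Calegari and A.~Walker, \emph{Isometric endomorphisms
of free groups}, New York J. Math. 17 (2011), 713--743.

\bibitem[CRS]{CRS} T.~Chinburg, A.~Reid and M.~Stover, \emph{Azumaya
algebras and canonical components}, Int. Math. Res. Not. (2022),
4969--5036.

\bibitem[CH]{CH} T.~Cochran and S.~Harvey, \emph{Homology and derived
series of groups}, Geom. Topol. 9 (2005), 2159--2191.

\bibitem[FF]{FF} F.~Fournier-Facio, \emph{Stable commutator length on
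free $\Q$-groups}, arXiv:2507.14009.

\bibitem[Fr]{Fr} R.~Frigerio, \emph{Bounded cohomology of discrete
groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\bibitem[GR]{GR} M.~Gerstenhaber and O.~Rothaus, \emph{The solution of
sets of equations in groups}, Proc. Nat. Acad. Sci. USA 48 (1962),
1531--1533.

\bibitem[Go]{Go} W.~Goldman, \emph{Topological components of spaces of
representations}, Invent. Math. 93 (1988), 557--607.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Volume and bounded cohomology}, Publ.
Math. IH\'ES 56 (1982), 5--99.

\bibitem[HPS]{HPS} M.~Heusener, J.~Porti and E.~Su\'arez Peir\'o,
\emph{Deformations of reducible representations of $3$-manifold groups
into $\mathrm{SL}_2(\C)$}, J. Reine Angew. Math. 530 (2001), 191--227.

\bibitem[Kn]{Kn} H.~Kneser, \emph{Die kleinste Bedeckungszahl innerhalb
einer Klasse von Fl\"achenabbildungen}, Math. Ann. 103 (1930), 347--358.

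\bibitem[Le1]{Le1} J.~Levine, \emph{Link concordance and algebraic
closure, II}, Invent. Math. 96 (1989), 571--592.

\bibitem[Le2]{Le2} J.~Levine, \emph{Concordance of boundary links},
J. Knot Theory Ramifications 16 (2007), 1111--1120.

\bibitem[Ma]{Ma} A.~Marchand, \emph{Isometric embeddings of surfaces for
scl}, arXiv:2302.04133.

\bibitem[Mi]{Mi} J.~Milnor, \emph{On the existence of a connection with
curvature zero}, Comment. Math. Helv. 32 (1958), 215--223.

\bibitem[St]{St} J.~Stallings, \emph{Homology and central series of
groups}, J. Algebra 2 (1965), 170--181.

\bibitem[Wo]{Wo} J.~Wood, \emph{Bundles with totally disconnected
structure group}, Comment. Math. Helv. 46 (1971), 257--273.

\end{thebibliography}

\end{document}
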